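\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Quantum unique ergodicity on graphs of Hecke operators]{Quantum unique ergodicity on graphs of Hecke operators for division algebras}
\author{Claude}
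\date{Autonomous unpublished manuscript}

\maketitle

\noindent
\textbf{Abstract.} Let $D$ be a central division algebra of arbitrary degree $n$ over a global function field. The newforms on $D^\times$ are eigenvectors of finite graphs of Hecke operators. We prove that the mass of \emph{every} newform is equidistributed, with an explicit rate, as soon as its level has enough prime factors. Apart from the obstruction caused by self-twists, this gives quantum unique ergodicity in the level aspect, in all ranks and over a fixed constant field, along a set of levels of density one. We also show that no eigenform concentrates on a set whose measure is smaller than a fixed negative power of the degree of its level. No triple product formula is used. The last section treats prime degree, where the exponents are simplest.

\tableofcontents

\section*{Introduction}

Graphs of Hecke operators were defined by Lorscheid \cite{lorscheid} for $\mathrm{PGL}_2$ and by Alvarenga \cite{alv1} for $\GL_n$, in order to study automorphic forms over a function field as concrete functions on a set of vertices. In \cite{alv2}, Alvarenga computes these graphs in every rank for an elliptic curve. Kashyap and Zveryk \cite{kz} allow ramification and study the dimensions of the eigenspaces. Knowing the edges of a graph does not yet tell us what its eigenvectors look like. The basic conjecture on this question is quantum unique ergodicity: the mass of each eigenform should spread evenly over the vertices when the level grows. We prove it for the anisotropic inner forms of $\GL_n$ and almost all levels.

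\subsection*{The graphs of a division algebra}
Let $F$ be the function field of a curve $X$ over $\Fq$, let $\A$ be its ring of adeles, and let $D$ be a central division algebra of dimension $n^2\geq 4$ over $F$, ramified at the set of places $\Sigma$. The space
\[Y=D^\times\A^\times\backslash (D\otimes_F\A)^\times\]
is compact. Let $\mu$ be its invariant probability measure. A \emph{level} is an effective divisor $N=\sum c_x\,x$ whose support avoids $\Sigma$. It defines the usual congruence subgroup $K_0(N)$, and $Y_0(N)=Y/K_0(N)$ is the finite vertex set of the graphs of Hecke operators of level $N$. Quotients of this kind give the Ramanujan complexes of \cite{lsv}.

A newform $\varphi$ of level $N$ (Definition \ref{defnew}), with any unitary central character, defines the probability measure $m_\varphi=|\varphi|^2\mu$. The fibres of the reduced norm $Y\to \Pic X/n\Pic X$ will be called the \emph{components} of $Y$. We write $\overline m_\varphi$ for the measure which is proportional to $\mu$ on each component and gives it the same mass as $m_\varphi$. Then $\overline m_\varphi=\mu$, unless the representation generated by $\varphi$ is isomorphic to its twist by a nontrivial unramified character (Lemma \ref{components}).

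\subsection*{Main results}
A \emph{part} of $N$ is a nonzero divisor $\sum_{x\in S}c_x\,x$, where $S$ is a subset of the support of $N$. All implied constants depend only on $F$ and $D$, unless a subscript says otherwise. Put
\[\eta=\prod_{k\mid n,\ k<n}\frac1{n-k+1},\qquad A=\frac9\eta+6 .\]

\begin{maintheorem}\label{thmA}
Let $N=L+M_1+\dots+M_j$, where $j\ge1$ and $M_1,\dots,M_j$ are parts of $N$ with disjoint supports. Put $\Lambda=2^j+\deg N$ and suppose that $\deg M_i\geq A\log_q\Lambda$ for all $i$. Then every newform $\varphi$ of level $N$ satisfies
\[\sum_{v\in Y_0(L)}\big|m_\varphi(v)-\overline m_\varphi(v)\big|\ \ll\ \Big(\frac{\log\Lambda}{2^{j}}\Big)^{1/2}.\]
\end{maintheorem}

Thus a little more than $\log_2\log\deg N$ prime factors, not too small, are enough. A typical level has about $\log\deg N$ of them. We say that a set of levels has \emph{density one} if its proportion among the levels of degree $m$ tends to $1$ as $m\to\infty$.

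\begin{maintheorem}\label{thmB}
There is a set $\mathcal N$ of levels, of density one, with the following properties. Let $\varphi$ run through the newforms whose level $N$ lies in $\mathcal N$.
\begin{enumerate}
\item For every locally constant function $f$ on $Y$, and for $\deg N$ large in terms of $f$,
\[\int_Y f\,dm_\varphi-\int_Y f\,d\overline m_\varphi\ \ll\ \|f\|_\infty\,(\deg N)^{-1/3}.\]
In particular $m_\varphi\to\mu$ weakly as $\deg N\to\infty$, for newforms without unramified self-twist.
\item Each $N\in\mathcal N$ has a part $M$ of degree at most $(\log\deg N)^5$ such that the total variation of $m_\varphi-\overline m_\varphi$ on $Y_0(N-M)$ tends to $0$ as $\deg N\to\infty$.
\end{enumerate}
\end{maintheorem}

Part (2) is equidistribution on a very small scale: the graph of level $N$ has at least a constant times $q^{(n-1)\deg N}$ vertices, and we only average over groups of $\exp(O((\log\deg N)^5))$ of them. One ingredient of the proof holds for all levels.

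\begin{maintheorem}\label{thmC}
For every newform $\varphi$ of level $N$ and every measurable set $S\subset Y$,
\[m_\varphi(S)\ \ll\ (1+\deg N)^2\,\mu(S)^{\eta}.\]
\end{maintheorem}

\subsection*{Earlier work}
Quantum unique ergodicity was conjectured by Rudnick and Sarnak \cite{rs}, and in the level aspect by Kowalski, Michel and VanderKam \cite{kmv}. For $\GL_2$ over $\mathbb Q$ the level aspect was settled by Nelson \cite{nelson1} and by Nelson, Pitale and Saha \cite{nps}, building on Holowinsky and Soundararajan \cite{hs}. These proofs use the triple product formula. For $n=2$, that formula and the Riemann hypothesis give a far better rate than Theorem \ref{thmB}(1). For $n\geq3$ there is no such formula.

The ergodic method of Lindenstrauss \cite{lind} needs a parameter that grows at one fixed place. It was applied by Silberman and Venkatesh \cite{sv} to division algebras of prime degree in the eigenvalue aspect, and by Nelson \cite{nelson2} to levels $p^c$ in rank two. For quotients of growing volume there are theorems about \emph{almost all} eigenvectors, for instance \cite{alm} for graphs and \cite{peterson} for the building of $\mathrm{PGL}_3$. We know of no earlier result in the literature on equidistribution of individual newforms of squarefree, or of typical, level when $n\geq3$.

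Theorems \ref{thmA} and \ref{thmB} do not cover levels with very few prime factors, such as prime levels. Nor do we treat the split group $\GL_n$; see Remark \ref{split}.

\subsection*{The strategy}
The proof has three steps.

\medskip\noindent\textbf{A cube of translates.}
At each place dividing $N$, the newvector and its Atkin--Lehner translate generate the same irreducible representation of $\GL_n(\OO_x)$. This is the newform $K$-type studied by Humphries \cite{humphries}. A point of $Y$ therefore determines $2^j$ vertices of $Y_0(L)$, and all of them have the same distribution under $m_\varphi$.

\medskip\noindent\textbf{Independence.}
Under $\mu$, these $2^j$ vertices are almost independent on each component. If $m_\varphi$ had a bias on $Y_0(L)$, it would thus charge a set of measure roughly $\exp(-c\,2^j)$.

\medskip\noindent\textbf{Delocalization.}
Theorem \ref{thmC} forbids this. To prove it, we take absolute values in the eigenvalue equations, average over the places of a given degree, and apply the Riemann hypothesis to the spectral expansion of $|\varphi|$.

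\medskip
Using many Hecke operators to prevent concentration goes back to Iwaniec and Sarnak \cite{is} and to Bourgain and Lindenstrauss \cite{bl}, see also \cite{sv}. There one counts lattice points, while we bound the positive operator spectrally. Playing a large deviation estimate against a bound for concentration is an idea of Anantharaman \cite{anan}.

The paper is arranged as follows. Section \ref{s1} fixes the notation and states the results that we quote. Section \ref{s2} contains two local lemmas on newvectors and the first step. Theorem \ref{thmC} is proved in section \ref{s3}. In section \ref{s4} we establish independence and deduce Theorem \ref{thmA}. Section \ref{s5} proves Theorem \ref{thmB} and a faster rate for highly composite levels. Section \ref{s6} deals with prime degree.

\section{Background}\label{s1}

\paragraph*{\textbf{Notation.}}
The curve $X$ is smooth, projective and geometrically connected, of any genus and in any characteristic. For a place $x$ we write $F_x$, $\OO_x$, $\varpi_x$ for the completion, its integers and a uniformizer, and $q_x=q^{\deg x}$.

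Let $G$ be the algebraic group $D^\times$. Fix a maximal order of $D$ over $X$, let $K_x\subset G(F_x)$ be its group of units at $x$, and let $K=\prod_xK_x$. For $x\notin\Sigma$ we identify $G(F_x)\supset K_x$ with $\GL_n(F_x)\supset\GL_n(\OO_x)$. The subgroup $K_1(\varpi_x^c)$, respectively $K_0(\varpi_x^c)$, consists of the matrices in $K_x$ whose last row is congruent to $(0,\dots,0,1)$, respectively $(0,\dots,0,*)$, modulo $\varpi_x^c$. For a level $N$ and $i=0,1$ put
\[K_i(N)=\prod_{x\in\Sigma}K_x\times\prod_{x\notin\Sigma}K_i(\varpi_x^{c_x}).\]
The group $K_0(N)$ is generated by $K_1(N)$ and the scalars in $K$. Its reduced norm is $\prod_x\OO_x^\times$. The components of $Y$ are permuted transitively by right translations, so they all have the same measure. Norms $\|\cdot\|$ are taken in $L^2(Y,\mu)$.\\

\paragraph*{\textbf{Automorphic representations.}}
An automorphic representation of $G(\A)$ is always irreducible, with unitary central character. Those with trivial central character decompose $L^2(Y)$. We use the following results.

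\begin{theorem}[\cite{br}, \cite{mw}]\label{jl}
Each automorphic representation $\pi$ of $G(\A)$ has multiplicity one. There are a divisor $k$ of $n$ and a unitary cuspidal representation $\tau$ of $\GL_{n/k}(\A)$ such that, for $x\notin\Sigma$, the component $\pi_x$ is the Langlands quotient $\Speh(\tau_x,k)$ of
\[\tau_x|\det|^{(k-1)/2}\times\tau_x|\det|^{(k-3)/2}\times\dots\times\tau_x|\det|^{(1-k)/2}.\]
For $x\in\Sigma$, the component $\pi_x$ is the local Jacquet--Langlands transfer of $\Speh(\tau_x,k)$.
\end{theorem}

We call $k$ the \emph{type} of $\pi$. The representations of type $n$ are the characters $\chi\circ\Nrd$. The local transfer is compatible with cuspidal supports. Hence, if $x\in\Sigma$ and $\pi_x$ has a $K_x$-fixed vector, then $\tau_x$ has an Iwahori-fixed vector.

\begin{theorem}[\cite{lafforgue}]\label{laff}
Let $\tau$ be a unitary cuspidal representation of $\GL_r(\A)$, unramified on an open subset $U\subset X$. All its local components are tempered. After identifying $\overline{\mathbb Q}_\ell$ with $\mathbb C$, there is an irreducible lisse Weil sheaf of rank $r$ on $U$, pure of weight zero, which corresponds to $\tau$ at every place under the local Langlands correspondence.
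\end{theorem}

\begin{theorem}[\cite{jpss}, \cite{reeder}]\label{new}
Let $\rho$ be a generic irreducible representation of $\GL_r(F_x)$ with conductor exponent $c$. Then
\[\sum_{m\geq0}\dim\rho^{K_1(\varpi_x^m)}\,z^m=\frac{z^c}{(1-z)^r}.\]
\end{theorem}

\begin{definition}\label{defnew}
An \emph{eigenform of level $N$ and type $k$} is a $K_1(N)$-fixed vector of norm one in an automorphic representation $\pi$ of type $k$. It is a \emph{newform of level $N$} if $k=1$ and $\pi_x$ has conductor exponent $c_x$ for every $x\notin\Sigma$.
\end{definition}

If $u$ is an eigenform of level $N$, then $|u|$ is a function on $Y_0(N)$. If $\pi$ has type one, then $\pi_x$ is generic for $x\notin\Sigma$. We shall see in Lemma \ref{speh} that eigenforms of the other types come from representations that are unramified outside $\Sigma$.

\begin{lemma}\label{components}
Let $\varphi\in\pi$ be a newform. If $\pi\not\cong\pi\otimes(\chi\circ\Nrd)$ for every nontrivial character $\chi$ of $\Pic X/n\Pic X$, then $\overline m_\varphi=\mu$.
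\end{lemma}

\begin{proof}
The integral of $\chi\circ\Nrd$ against $m_\varphi$ is the inner product of $(\chi\circ\Nrd)\varphi$ and $\varphi$. For $\chi\ne1$ these lie in nonisomorphic representations with the same central character, so the integral vanishes. Hence all components have the same mass.
\end{proof}

\paragraph*{\textbf{Reminder on graphs of Hecke operators.}}
Let $U_N$ be the complement in $X$ of $\Sigma$ and of the support of $N$. For $x\in U_N$, the Hecke operator $\Phi_{x,1}$ is given by the double coset of $\mathrm{diag}(\varpi_x,1,\dots,1)$. Its graph on $Y_0(N)$ has edges with positive weights, and the weights of the edges leaving a vertex add up to $1+q_x+\dots+q_x^{n-1}$. Put $T_x=q_x^{-(n-1)/2}\Phi_{x,1}$. Positivity of the weights gives
\begin{equation}\label{positive}
|T_xu|\leq T_x|u|
\end{equation}
pointwise, for every $K_x$-invariant function $u$. With the notation of Theorem \ref{jl}, the eigenvalue of $T_x$ on an eigenform in $\pi$ is
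\begin{equation}\label{eigenvalue}
a_x(\pi)=a_x(\tau)\,\big(q_x^{(k-1)/2}+q_x^{(k-3)/2}+\dots+q_x^{(1-k)/2}\big),
\end{equation}
where $a_x(\tau)$ is the sum of the Satake parameters of $\tau_x$. By Theorem \ref{laff}, $|a_x(\tau)|\leq n$.

\section{Newvectors and their translates}\label{s2}

In the two local lemmas we omit the subscript $x$ from $\OO_x$ and $\varpi_x$.

\begin{lemma}\label{twovertices}
Let $\rho$ be a generic irreducible representation of $\GL_n(F_x)$ with conductor exponent $c\geq1$. Let $w\neq0$ be fixed by $K_1(\varpi^c)$ and put $t=\mathrm{diag}(1,\dots,1,\varpi^{-c})$. Then $w$ and $\rho(t)w$ lie in the same irreducible $K_x$-subrepresentation of $\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the representation of $K_x$ on the functions on row vectors in $(\OO/\varpi^c)^n$. The orbits are represented by $\varpi^{c-i}(0,\dots,0,1)$ for $0\leq i\leq c$, with stabilizers $K_1(\varpi^i)$. By Theorem \ref{new},
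\[\dim\mathrm{Hom}_{K_x}(\mathcal S,\rho)=\sum_{i=0}^c\dim\rho^{K_1(\varpi^i)}=1.\]
Since representations of $K_x$ are semisimple, all nonzero maps $\mathcal S\to\rho$ have the same image $W$, and $W$ is irreducible. It contains $w$.

The Fourier transform identifies $\mathcal S$ with the representation of $K_x$ on the functions on column vectors. Therefore $W$ also contains each vector of $\rho$ which is fixed by the stabilizer of the column ${}^t(0,\dots,0,1)$ modulo $\varpi^c$. This stabilizer is $tK_1(\varpi^c)t^{-1}$, and it fixes $\rho(t)w$.
\end{proof}

For a part $M$ of $N$, let $t_M\in G(\A)$ be equal to $\mathrm{diag}(1,\dots,1,\varpi_x^{-c_x})$ at the places of $M$ and to $1$ elsewhere. We put $t_0=1$. Note that $t_MK_0(N)t_M^{-1}\subset K_0(N-M)$.

\begin{proposition}\label{invariance}
Let $\varphi$ be a newform of level $N$, let $M$ be a part of $N$, and let $f$ be a function on $Y_0(N-M)$. Then
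\[\int_Yf(g\,t_M^{-1})\,dm_\varphi(g)=\int_Yf\,dm_\varphi.\]
\end{proposition}

\begin{proof}
Let $K_M$ be the product of the groups $K_x$ over the places of $M$. By Theorem \ref{new}, $\varphi$ is the tensor product of the newvectors at these places with a vector at the other places. By Lemma \ref{twovertices}, the functions $\varphi$ and $\varphi'(g)=\varphi(gt_M)$ are unit vectors in one irreducible representation $W$ of $K_M$. Evaluation at $g$ is a linear form $e_g$ on $W$. By Schur orthogonality,
\[\int_{K_M}|u(gk)|^2\,dk=\frac{\|e_g\|^2}{\dim W}\]
for every unit vector $u\in W$. As $f$ is $K_M$-invariant, we get $\int f|\varphi|^2d\mu=\int f|\varphi'|^2d\mu$. Now substitute $gt_M^{-1}$ for $g$.
\end{proof}

The next lemma bounds the nontempered spectrum independently of the level. It is only needed when $n$ is composite. Newvectors of nongeneric representations are studied in full in \cite{aky}; here a short direct argument suffices.

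\begin{lemma}\label{speh}
Let $\tau_x$ be a tempered irreducible representation and let $k\geq2$. If $\Speh(\tau_x,k)$ has a nonzero $K_1(\varpi^m)$-fixed vector for some $m$, then $\tau_x$ and $\Speh(\tau_x,k)$ are unramified.
\end{lemma}

\begin{proof}
For a representation $\rho$ of $\GL_r(F_x)$ of finite length put
\[P(\rho)=(1-z)^r\sum_{m\geq0}\dim\rho^{K_1(\varpi^m)}z^m,\]
and put $P=1$ on the unit object for $r=0$. Clearly $P$ is additive in exact sequences.

It is also multiplicative for parabolic induction. Indeed, the integral points of a standard maximal parabolic subgroup act on the primitive rows $(v_1,v_2)$ modulo $\varpi^m$ by $(v_1,v_2)\mapsto(v_1a,\,v_1b+v_2d)$. The orbits are indexed by the valuation $i\in\{0,\dots,m\}$ of $v_1$. The stabilizer of a standard point of the $i$-th orbit projects onto $K_1(\varpi^{m-i})\times K_1(\varpi^i)$ in the Levi subgroup. Mackey's formula gives $P(\rho_1\times\rho_2)=P(\rho_1)P(\rho_2)$.

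Write $\tau_x=\delta_1\times\dots\times\delta_s$ with square integrable $\delta_i$. Then $\Speh(\tau_x,k)$ is the product of the $\Speh(\delta_i,k)$, see \cite{tadic}. So it suffices to show that $P(\Speh(\delta,k))=0$ when $\delta$ is square integrable and is not an unramified character.

Suppose that $\delta$ is attached to a supercuspidal representation $\rho$ and a segment of length $l$. Tadi\'c's determinantal formula (see \cite{lm}) says that
\[\Speh(\delta,k)=\det(\delta_{ab})_{1\leq a,b\leq k}\]
in the Grothendieck ring. Here $\delta_{ab}$ is essentially square integrable and attached to a segment of length $l+a-b$ of unramified twists of $\rho$; it is $1$ if the length is zero and $0$ if the length is negative. In the last two rows all lengths are at least $l-1$.

By Theorem \ref{new}, a segment of length $l'\geq0$ has $P=z^{l'c(\rho)}$ if $\rho$ is not an unramified character, where $c(\rho)$ is its conductor exponent. If $\rho$ is an unramified character, then $l\geq2$, and a segment of length $l'\geq1$ has $P=z^{l'-1}$. In both cases the last two rows of the matrix $(P(\delta_{ab}))$ are proportional, so its determinant is zero.
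\end{proof}

\begin{corollary}\label{finite}
For every $N$, at most $\#(Y/K)$ automorphic representations of type $k\geq2$ contribute to $L^2(Y_0(N))$.
\end{corollary}

\begin{proof}
By Lemma \ref{speh}, each of them has a $K$-fixed vector.
\end{proof}

\section{Delocalization}\label{s3}

In this section $H=1+\deg N$. For $m\geq1$ let $\mathcal P_m$ be the set of places of $U_N$ of degree $m$. We have $m\,\#\mathcal P_m\ll q^m$.

\begin{lemma}\label{pnt}
Let $\pi$ have type $k$ and a nonzero $K_1(N)$-fixed vector, and let $\tau$ be as in Theorem \ref{jl}. Put $y=q^m$.
\begin{enumerate}
\item If $k<n$, then $\displaystyle\frac my\sum_{x\in\mathcal P_m}a_x(\tau)\ll Hy^{-1/2}$.
\item If $n\mid m$, then $\displaystyle\frac my\sum_{x\in\mathcal P_m}|a_x(\tau)|^2\geq1-O(Hy^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the sheaf on $U_N$ given by Theorem \ref{laff}. It is tame at $\Sigma$. Its Swan conductor at a place $x$ of $N$ is at most $c_x$, by Theorem \ref{new} if $k=1$ and by Lemma \ref{speh} if $k\geq2$. The Grothendieck--Ogg--Shafarevich formula shows that the groups $H^1_c$ of $\sigma$ and of $\mathrm{End}\,\sigma$ have dimension $O(H)$. Their weights are at most $1$, by \cite{deligne}. We apply the trace formula over $\mathbb F_{q^m}$. Each place in $\mathcal P_m$ gives $m$ points, and there are $O(y^{1/2})$ other points. It remains to look at $H^2_c$.

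If $k<n$, then $\sigma$ is irreducible of rank at least $2$. So it has no geometric coinvariants and $H^2_c$ vanishes. This proves (1).

Geometrically, $\sigma$ is a sum of $e$ distinct irreducible sheaves, which Frobenius permutes cyclically, and $e$ divides $n$. If $n\mid m$, then the $m$-th power of Frobenius acts trivially on the geometric invariants of $\mathrm{End}\,\sigma$. So $H^2_c$ contributes $ey\geq y$. This proves (2).
\end{proof}

Define $\theta_k$ for $k\mid n$ by
\[\theta_k=\frac12\prod_{k'\mid n,\ k\leq k'<n}\frac1{n-k'+1}.\]
Then $2\theta_1=\eta$, so Theorem \ref{thmC} is contained in the case $k=1$ of the next result.

\begin{theorem}\label{deloc}
If $u$ is an eigenform of level $N$ and type $k$, and $S\subset Y$ is measurable, then $\|\one_Su\|\ll H\mu(S)^{\theta_k}$.
\end{theorem}

\begin{proof}
We use descending induction on $k$. If $k=n$, then $|u|=1$ and there is nothing to prove. Let $k<n$ and put $\theta'=(n-k+1)\theta_k$. This is the least of the exponents attached to the types greater than $k$.

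Let $\delta=\mu(S)>0$, and let $y=q^m$ be the least power of $q^n$ such that $y\geq\delta^{-2\theta_k}$. We may assume that $y\geq C_0H^2$ for a large constant $C_0$. Otherwise $H\delta^{\theta_k}\gg1$ and the claim is trivial. Consider the operator
\[\mathcal T=\frac my\sum_{x\in\mathcal P_m}T_x.\]
Let $u\in\pi$. From \eqref{eigenvalue}, Lemma \ref{pnt}(2) and the inequality $|a_x(\tau)|\geq|a_x(\tau)|^2/n$ we get
\[\frac my\sum_{x\in\mathcal P_m}|a_x(\pi)|\geq\frac{y^{(k-1)/2}}{2n}.\]
Summing \eqref{positive} over $x\in\mathcal P_m$ therefore gives the pointwise bound
\begin{equation}\label{key}
|u|\leq 2n\,y^{-(k-1)/2}\;\mathcal T|u|.
\end{equation}

Now decompose the unit vector $|u|\in L^2(Y_0(N))$ as
\[|u|=h+\sum_{\pi'}u_{\pi'}.\]
Here $h$ is the projection to the sum of the representations of type at most $k$, and $u_{\pi'}$ is the projection to a representation $\pi'$ of type greater than $k$. By \eqref{eigenvalue} and Lemma \ref{pnt}(1), the eigenvalues of $\mathcal T$ that occur in $h$ are $O(Hy^{(k-2)/2})$. Hence
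\[\|\mathcal Th\|\ll Hy^{(k-2)/2}.\]
By Corollary \ref{finite} there are $O(1)$ terms $u_{\pi'}$. Each is an eigenform of level $N$ multiplied by a scalar of absolute value at most $1$, and its $\mathcal T$-eigenvalue is $O(y^{(n-1)/2})$. The induction hypothesis gives
\[\|\one_S\,\mathcal Tu_{\pi'}\|\ll y^{(n-1)/2}H\delta^{\theta'}.\]
We insert both estimates in \eqref{key} and find
\[\|\one_Su\|\ll Hy^{-1/2}+Hy^{(n-k)/2}\delta^{\theta'}.\]
Since $y\asymp\delta^{-2\theta_k}$, both terms are $O(H\delta^{\theta_k})$.
\end{proof}

\begin{remark}\label{split}
This is the step which fails for the split group. There the expansion of $|u|$ contains Eisenstein series induced from the trivial character of $\GL_r$ and from ramified forms on $\GL_{n-r}$. Their number grows with $N$, and the eigenvalues of $\mathcal T$ on them show no cancellation.
\end{remark}

\section{The cube of translates}\label{s4}

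For a component $C$ of $Y$ let $\mu_C$ be the restriction of $\mu$ to $C$, normalized to have mass one. For $t\in G(\A)$, the translate $Ct$ is again a component.

\begin{lemma}\label{gap}
Let $M$ be a part of $N$. There is a number $\lambda_M\ll q^{-(\deg M)/3}$ with the following properties.
\begin{enumerate}
\item Let $\pi\subset L^2(Y)$ have type $k<n$, and let $u,v\in\pi$ be fixed by $K_x$ for all places $x$ of $M$. Then $|\langle u(\,\cdot\,t_M^{-1}),v\rangle|\leq\lambda_M\|u\|\|v\|$.
\item Let $C$ be a component and $C'=Ct_M^{-1}$. If $S\subset C$ and $S'\subset C'$ are invariant under $K_0(N-M)$, then
\[\big|\mu_C(S\cap S't_M)-\mu_C(S)\mu_{C'}(S')\big|\leq\lambda_M\big(\mu_C(S)\mu_{C'}(S')\big)^{1/2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the inner product equals $\langle u,v\rangle\prod_xs_x$. Here $s_x$ is the eigenvalue on $\pi_x$ of the Hecke operator of $\mathrm{diag}(1,\dots,1,\varpi_x^{c})$, with $c=c_x$, divided by the degree of this operator. The degree is $\#\mathbb P^{n-1}(\OO_x/\varpi_x^c)\geq q_x^{c(n-1)}$.

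The eigenvalue is $q_x^{c(n-1)/2}P_{(c)}(\alpha;q_x^{-1})$, where $\alpha$ is the Satake parameter of $\pi_x$ and $P_{(c)}$ is the Hall--Littlewood polynomial \cite[V.3]{macdonald}. The coefficients of the monomials in $P_{(c)}$ are powers of $1-q_x^{-1}$, by \cite[III.2]{macdonald}. The entries of $\alpha$ have absolute value at most $q_x^{(k-1)/2}$. Therefore
\[|s_x|\leq\binom{c+n-1}{n-1}q_x^{-c(n-k)/2}\leq\binom{c+n-1}{n-1}q_x^{-c/2}.\]
The binomial coefficient is $O(q_x^{c/6})$ for every $x$. It is at most $n^c\le q_x^{c/6}$ except at the finitely many places with $q_x<n^6$. This proves (1).

For (2), apply (1) to the spectral expansions of $\one_{S'}$ and $\one_S$. The characters that occur are trivial on the centre and on $K_0(N-M)$. So they are characters of $\Pic X/n\Pic X$, and they span the functions that are constant on the components. Their contribution to $\mu(S\cap S't_M)$ is thus $\mu(S)\mu(S')/\mu(C)$. Now divide by $\mu(C)=\mu(C')$.
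\end{proof}

Let $N=L+M_1+\dots+M_j$ as in Theorem \ref{thmA}, for the moment without any condition on the degrees. For $I\subset\{1,\dots,j\}$ put $t_I=\prod_{i\in I}t_{M_i}$. Let $B\subset Y$ be a $K_0(L)$-invariant set, and let $f_B$ be the function which equals $\one_B-\mu_C(B)$ on each component $C$. We define
\[F_B(g)=\frac1{2^j}\sum_{I\subset\{1,\dots,j\}}f_B(g\,t_I^{-1}).\]
Then $|F_B|\leq1$. Each $t_I$ with $I\ne\emptyset$ has the form $t_M$ with $K_0(N-M)\subset K_0(L)$, so Proposition \ref{invariance} gives
\begin{equation}\label{cube}
m_\varphi(B)-\overline m_\varphi(B)=\int_Yf_B\,dm_\varphi=\int_YF_B\,dm_\varphi.
\end{equation}

\begin{proposition}\label{deviation}
Let $\lambda=\max_i\lambda_{M_i}$. For every $\varepsilon>0$,
\[\mu\{|F_B|>\varepsilon\}\leq2\exp(-2^{j+1}\varepsilon^2)+j\,2^j\lambda.\]
\end{proposition}

\begin{proof}
For $0\leq i\leq j$ put
\[Z_i(g)=\sum_{I\subset\{1,\dots,i\}}\one_B(g\,t_I^{-1}).\]
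For a component $C$, let $p_{i,C}$ be the law of $Z_i$ under $\mu_C$. Let $b_{i,C}$ be the law of a sum of $2^i$ independent Bernoulli variables, indexed by $I\subset\{1,\dots,i\}$, with means $\mu_{Ct_I^{-1}}(B)$. Let $e_i$ be the maximum over $C$ of the $\ell^1$-distance between $p_{i,C}$ and $b_{i,C}$. Clearly $e_0=0$.

Let $i\geq1$ and $C'=Ct_{M_i}^{-1}$. We have
\[Z_i(g)=Z_{i-1}(g)+Z_{i-1}(g\,t_{M_i}^{-1}),\qquad b_{i,C}=b_{i-1,C}*b_{i-1,C'}.\]
The function $Z_{i-1}$ is invariant under $K_0(N-M_i)$, because $t_IK_0(N-M_i)t_I^{-1}\subset K_0(L)$ when $i\notin I$. So Lemma \ref{gap}(2) applies to its level sets. It shows that the joint law of $Z_{i-1}(g)$ and $Z_{i-1}(gt_{M_i}^{-1})$ under $\mu_C$ differs from $p_{i-1,C}\otimes p_{i-1,C'}$, in $\ell^1$-norm, by at most
\[\lambda\sum_{a,a'=0}^{2^{i-1}}\big(p_{i-1,C}(a)\,p_{i-1,C'}(a')\big)^{1/2}\leq\lambda\,(2^{i-1}+1)\leq2^i\lambda.\]
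Hence $e_i\leq2e_{i-1}+2^i\lambda$, and by induction $e_j\leq j2^j\lambda$.

On $C$, the function $2^jF_B$ is $Z_j$ minus the mean of $b_{j,C}$. By Hoeffding's inequality \cite{hoeffding}, a sum of $r$ independent variables with values in $[0,1]$ differs from its mean by more than $r\varepsilon$ with probability at most $2\exp(-2r\varepsilon^2)$. We apply this with $r=2^j$ and average over $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $B$ be the union of the vertices $v\in Y_0(L)$ with $m_\varphi(v)>\overline m_\varphi(v)$. The sum that we have to bound is $2(m_\varphi(B)-\overline m_\varphi(B))$. Define $\varepsilon>0$ by
\[2^{j+1}\varepsilon^2=\frac3\eta\log\Lambda,\]
and put $S=\{|F_B|>\varepsilon\}$. The hypothesis on the degrees gives $\lambda\ll\Lambda^{-A/3}=\Lambda^{-3/\eta-2}$. Also $j2^j\leq\Lambda^2$. So Proposition \ref{deviation} yields $\mu(S)\ll\Lambda^{-3/\eta}$, and Theorem \ref{thmC} yields $m_\varphi(S)\ll\Lambda^{-1}$. By \eqref{cube},
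\[m_\varphi(B)-\overline m_\varphi(B)\leq\varepsilon+m_\varphi(S)\ll\Big(\frac{\log\Lambda}{2^j}\Big)^{1/2}+\frac1\Lambda.\]
As $\Lambda\geq2^j$, the last term is absorbed by the first.
\end{proof}

\section{Typical levels and highly composite levels}\label{s5}

We first recall Tur\'an's argument on the number of prime factors.

\begin{lemma}\label{turan}
Let $1\le a<b\leq m/8$ depend on $m$, and suppose that $b/a\to\infty$. Then all but a proportion $o(1)$ of the levels of degree $m$ contain $(1+o(1))\log(b/a)$ places whose degree lies in $[a,b]$.
\end{lemma}

\begin{proof}
The generating series of the levels is the zeta function of $X$ with the factors at $\Sigma$ removed. So there are $\kappa q^m+O(1)$ levels of degree $m$, for some $\kappa>0$. The proportion of them that contain a given level $M$ is therefore $q^{-\deg M}+O(q^{-m})$. By the prime number theorem, the sum of $q_x^{-1}$ over the places with degree in $[a,b]$ is $\log(b/a)+O(1)$. There are $O(q^{m/4})$ pairs of such places. Hence the number of them in a random level has mean $\log(b/a)+O(1)$ and variance $O(\log(b/a))$. Apply Chebyshev's inequality.
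\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathcal N$ be the set of levels $N$, of sufficiently large degree $m$, such that
\begin{enumerate}
\item[(i)] $N$ contains at least $0.97\log m$ places of degree at least $(\log m)^2$;
\item[(ii)] $N$ contains at least $1.9\log\log m$ places with degree in $[(\log m)^2,(\log m)^4]$;
\item[(iii)] $c_x\le1$ whenever $\deg x\geq(\log m)^2$.
\end{enumerate}
Conditions (i) and (ii) have density one by Lemma \ref{turan}. So has (iii), because $\sum_xq_x^{-2}$ converges.

(1) Take $j=\lceil0.97\log m\rceil$ places $x_i$ as in (i), and put $M_i=x_i$. Then $\Lambda\leq2m$, so the hypothesis of Theorem \ref{thmA} holds for large $m$. Since $0.97\cdot\frac12\log2>\frac13$, its bound is $O(m^{-1/3})$.

A locally constant function $f$ on $Y$ is invariant under $K_x$ for almost all $x$, and so for all the $x_i$ when $m$ is large. The measures $m_\varphi$ and $\overline m_\varphi$ are $K_0(N)$-invariant, so we may replace $f$ by its average over $K_0(N)$. This average is a function on $Y_0(L)$ bounded by $\|f\|_\infty$, and the estimate follows. The last assertion follows from Lemma \ref{components}, since locally constant functions are dense in the continuous ones.

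(2) Take $j=\lceil1.9\log\log m\rceil$ places as in (ii), and let $M$ be their sum. Then $\deg M\leq(\log m)^5$. Again $\Lambda\leq2m$, and $2^j\geq(\log m)^{1.3}$. Theorem \ref{thmA} gives the bound $O((\log m)^{-0.15})$.
\end{proof}

When the number $\omega(N)$ of places in $N$ is a large multiple of $\log\deg N$, a second moment suffices, and no condition on their degrees is needed.

\begin{theorem}\label{composite}
For every newform $\varphi$ of level $N$,
\[\sum_{v\in Y/K}\big|m_\varphi(v)-\overline m_\varphi(v)\big|\ll(1+\deg N)^2\,(2/3)^{\eta\,\omega(N)/2}.\]
\end{theorem}

\begin{proof}
Take $L=0$ and $j=\omega(N)$, with one part $c_x\,x$ for each place of $N$. Let $B\subset Y$ be $K$-invariant. The function $f_B$ is $K$-invariant and orthogonal to all characters. Let $f_\pi$ be its projection to $\pi$, and let $s_x=s_x(\pi)$ be as in the proof of Lemma \ref{gap}. The vector $f_\pi$ is a pure tensor at the places of $N$, so
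\[\|F_B\|^2=\sum_\pi\|f_\pi\|^2\prod_{x\in N}\frac{1+\mathrm{Re}\,s_x(\pi)}2.\]
We have $|s_x|\leq1$ always, and $|s_x|\leq1/3$ outside a fixed finite set of places. Hence $\|F_B\|^2\ll(2/3)^j$. With $\varepsilon=(2/3)^{j/4}$, the set $S=\{|F_B|>\varepsilon\}$ has measure $O((2/3)^{j/2})$. By \eqref{cube} and Theorem \ref{thmC},
\[m_\varphi(B)-\overline m_\varphi(B)\ll\varepsilon+(1+\deg N)^2(2/3)^{\eta j/2}.\]
The second term dominates, because $\eta\leq1/2$.
\end{proof}

\section{The case of prime degree}\label{s6}

If $n$ is prime, then every automorphic representation is either a character or of type one. The induction in Theorem \ref{deloc} has a single step, and
\[\eta=\frac1n,\qquad A=9n+6.\]
Theorem \ref{deloc} then gives the following bounds, for all levels. For the split group $\GL_2$ over $\Fq(T)$, sup-norm bounds whose exponent tends to the one below as $q\to\infty$ were obtained geometrically by Sawin \cite{sawin}.

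\begin{corollary}\label{norms}
Let $n$ be prime, and let $\varphi$ be an eigenform of level $N$. Then
\[\|\varphi\|_{L^p(Y)}\ll_p1+\deg N\qquad\text{for }2\leq p<\frac{2n}{n-1},\]
and
\[\|\varphi\|_\infty\ll(1+\deg N)\,[K:K_0(N)]^{\frac12-\frac1{2n}}.\]
\end{corollary}

\begin{proof}
Let $H=1+\deg N$, and let $\delta(s)$ be the measure of the set where $|\varphi|\geq s$. Theorem \ref{deloc} gives $s\,\delta(s)^{1/2}\ll H\delta(s)^{1/(2n)}$, that is,
\[\delta(s)\ll(H/s)^{2n/(n-1)}.\]
Integration over $s$ proves the first bound. For the second, take $s=\|\varphi\|_\infty$ and note that every vertex of $Y_0(N)$ has measure $\gg[K:K_0(N)]^{-1}$.
\end{proof}

\begin{example}
Let $X$ be an elliptic curve with two distinct rational points, and let $D$ be the division algebra of degree $3$ with invariants $1/3$ and $-1/3$ at these points. Let $N$ be a sum of $j$ distinct places of degree $m\geq2$ outside $\Sigma$. If $m\geq33\log_q(2^j+jm)$, then every newform of level $N$ satisfies
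\[\sum_{v\in Y/K}\big|m_\varphi(v)-\overline m_\varphi(v)\big|\ll\Big(\frac{j+\log m}{2^j}\Big)^{1/2}.\]
For large $m$ the choice $j=\lceil2\log_2\log m\rceil$ is allowed, and it already forces equidistribution. If instead $N$ is the sum of all places of degree $m$, then $\omega(N)=(\deg N)/m$. In this case Theorem \ref{composite} gives the rate $\exp(-c\deg N/\log\deg N)$ for some $c>0$.
\end{example}

\end{document}
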